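\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb C}\nc{\F}{\mathbb F}\nc{\Z}{\mathbb Z}\nc{\WW}{\mathbb W}
\nc{\cO}{\mathcal O}\nc{\cC}{\mathcal C}\nc{\cY}{\mathcal Y}\nc{\cP}{\mathcal P}
\nc{\cB}{\mathcal B}\nc{\cA}{\mathcal A}\nc{\cK}{\mathcal K}\nc{\cJ}{\mathcal J}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fk}{\mathfrak k}\nc{\fl}{\mathfrak l}
\nc{\fu}{\mathfrak u}\nc{\fp}{\mathfrak p}\nc{\ft}{\mathfrak t}\nc{\fm}{\mathfrak m}
\nc{\fo}{\mathfrak o}\nc{\fL}{\mathfrak L}\nc{\fsl}{\mathfrak{sl}}
\nc{\al}{\alpha}\nc{\be}{\beta}\nc{\la}{\lambda}\nc{\ot}{\otimes}
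\nc{\ol}{\overline}\nc{\wh}{\widehat}\nc{\bn}{\mathbf n}\nc{\sff}{\mathsf f}
\nc{\Ch}{\mathsf{Ch}}\nc{\Des}{\mathsf{Des}}\nc{\Sep}{\mathsf{Sep}}\nc{\sD}{\mathsf D}
\nc{\End}{\mathsf{End}}\nc{\Ad}{\mathsf{Ad}}\nc{\ad}{\mathsf{ad}}\nc{\id}{\mathsf{id}}
\nc{\Ins}{I_{\mathsf{ns}}}

\begin{document}

\title[Irreducible representations of quantum affine symmetric pairs]
{Finite-dimensional irreducible representations of quantum affine symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_q\fk\subset U_q\wh\fg$ be a quantum symmetric pair of twisted or untwisted affine type, with arbitrary Satake diagram, specializable parameters and generic $q$. We classify the irreducible $U_q\fk$-modules which occur in finite-dimensional $U_q\wh\fg$-modules. They are parametrized by Drinfeld polynomials, taken modulo an involution induced by the universal K-matrix, together with two Weyl chambers. We deduce that their Grothendieck group is free of finite rank over an explicit quotient of the Grothendieck ring of $U_q\wh\fg$. Finally, we prove that an arbitrary finite-dimensional irreducible $U_q\fk$-module of type $\mathbf 1$ belongs to this list if and only if the weights of a suitable classical limit are integral, a condition which is automatic for several families of Satake diagrams.
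\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
In this paper, we prove an analogue for quantum affine symmetric pairs of the Chari--Pressley classification by Drinfeld polynomials \cite{CP95,CP98}. The statement and its proof are uniform in the affine Satake diagram. They require neither a loop presentation nor an R-matrix presentation of the coideal subalgebra.

\subsection{}
Let $U=U_q\wh\fg$ be a quantum affine algebra and $\cC$ its category of finite-dimensional modules of type $\mathbf 1$. A Satake diagram determines an involution $\theta$ of $\wh\fg$ and, by Kolb \cite{Ko14}, a coideal subalgebra $\cB=U_q\fk\subset U$ quantizing $\fk=\wh\fg^{\theta}$. Appel and Vlaar \cite{AV22} equipped every such pair with a universal K-matrix. On objects of $\cC$, it produces $\cB$-intertwiners which solve a reflection equation with a spectral parameter \cite{AV25}. Thus, $\cB$ is the symmetry algebra of an integrable boundary, and one is led to ask which irreducible $\cB$-modules such a boundary can carry.

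We denote by $\cC_\theta$ the category of finite-dimensional $\cB$-modules all of whose composition factors occur in restrictions of objects of $\cC$. It is the smallest Serre subcategory which contains the trivial module and is stable under tensoring with $\cC$.

\subsection{}
Finite-dimensional irreducible modules have been classified by Ito and Terwilliger for the $q$-Onsager algebra and its augmented version \cite{IT10}, and by Gow and Molev for the symplectic twisted $q$-Yangians \cite{GM10}. For several twisted Yangians of classical type, see \cite{Mo98,GRW}. These works rest on presentations specific to the type. In (quasi-)split types, boundary $q$-characters are studied in \cite{LP25,ALPV26}, in line with the programme outlined in \cite{AV24}.

For general affine Satake diagrams, one knows the one-dimensional modules \cite{Sc26} and the irreducible modules at $q=1$ \cite{NSS12,Wa25}. In finite type, Kolb and Meereboer \cite{KM26} have shown, assuming a conjecture on absolute simplicity, that irreducible integrable modules remain irreducible at $q=1$. This fails in affine type, as it already does for $U$.

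\subsection{}
Our answer has two ingredients. Let $\cY$ be the set of fundamental $U$-modules, so that a tuple of Drinfeld polynomials is a finite multiset in $\cY$. The universal K-matrix gives rise to an involution $\iota$ of $\cY$, which inverts the spectral parameter. Let $\cP$ be the set of finite multisets in $\cY/\iota$.

Next, $\theta$ acts on the spectral line $\C^\times$ by an inversion. Over its two fixed points, it induces involutions $\theta_\pm$ of the underlying simple Lie algebra. Let $K_\pm$ be their fixed subgroups in the simply connected group. The roots of the simple Lie algebra cut the dominant cone of $K_\pm$ into a finite set $\Ch_\pm$ of Weyl chambers.

We prove that there is a bijection (Theorem \ref{thm:main})
\[
\cP\times\Ch_+\times\Ch_-\;\xrightarrow{\ \sim\ }\;
\{\text{irreducible objects of }\cC_\theta\}/\simeq .
\]
More precisely, for $P\in\cP$, every chamber singles out a composition factor of the corresponding tensor product of fundamental modules. Each wall between chambers carries a distinguished point of $\cY/\iota$. Two chambers give the same module exactly when no wall separating them has its point in $P$.

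\subsection{}
As a consequence, $K_0(\cC_\theta)$ is a \emph{free} module of rank $|\Ch_+|\,|\Ch_-|$ over the polynomial ring $K_0(\cC)/([V_y]-[V_{\iota y}])$ (Theorem \ref{thm:K0}). This is a quantum affine counterpart of the Pittie--Steinberg theorem \cite{St75}. In particular, the K-matrix accounts for all linear relations among the classes of restricted modules.

We also characterize $\cC_\theta$ intrinsically (Theorem \ref{thm:type1}). Every irreducible $\cB$-module of type $\mathbf 1$ factors uniquely as $M^0\ot L$, where $M^0$ has a limit at $q=1$ and $L$ is an irreducible $U$-module whose spectral parameters vanish at $q=1$. It lies in $\cC_\theta$ if and only if the weights of the limit of $M^0$ are weights of $K_+\times K_-$. If $K_\pm$ are simply connected, we therefore obtain all irreducible modules of type $\mathbf 1$.

\subsection{}
The main difficulty is that $\cB$ does not in general contain a Cartan subalgebra large enough for a highest weight theory. We use instead that, in any finite-dimensional quotient, $\fk$ acquires a separate Cartan subalgebra at each point of the spectral line. As in modular representation theory, we lift the corresponding weight idempotents to a completion of $\cB$.

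At $q=1$, the corner algebra at a weight of maximal norm is bounded above by identities of Garland type \cite{Ga78}. This follows the theory of global Weyl modules \cite{CP01,FMS13,CKO17}, except that we truncate by a ball and let the Borel subalgebra depend on the weight. For generic $q$, the corner algebra maps to functions of the spectral parameters, and the K-matrix forces these to be invariant under inversions. The two bounds match. Different chambers are then compared by an $\fsl_2$-argument modelled on Demazure functors \cite{Jo85}.

\subsection{}
Our results do not exhaust all finite-dimensional $\cB$-modules. We do not classify modules with non-integral classical weights, such as spinor modules, nor those which are not of type $\mathbf 1$, such as the analogues of the nonclassical modules of \cite{IK05}. Pseudo-symmetric pairs are not considered. The point attached to a wall is characterized in terms of one fundamental module, but we give no closed formula for it.

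\subsection{Outline}
In Section \ref{s:qsp}, we set up integral forms and construct $\iota$. Section \ref{s:classical} contains the results at $q=1$. We deform them in Section \ref{s:deform} and prove the main theorems in Section \ref{s:main}. Examples are given in Section \ref{s:ex}.

\section{Quantum affine symmetric pairs}\label{s:qsp}

In this section, we fix our conventions, which are those of \cite{AV22}, and collect the known results that we use. Modules over $U$ and $\cB$ are finite-dimensional.

\subsection{The ground field}
Let $\F$ be the algebraic closure of $\C((q-1))$, with valuation ring $\cO$ and maximal ideal $\fm$. There is a field isomorphism $\F\simeq\C$ taking $q$ to any given transcendental number, so our results apply to these values of $q$. The ring $\cO$ is the union of the rings $\fo=\C[[\pi]]$ with $\pi^n=q-1$. Each argument below involves finitely many scalars, and we replace $\cO$ by a sufficiently large $\fo$ when convenient.

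A bar over an algebraic object denotes reduction modulo $\fm$ or $\pi$. The composition factors of the reduction of a module do not depend on the choice of a stable lattice, and they are additive in exact sequences.

\subsection{Satake diagrams}
Let $\wh\fg$ be the derived Kac--Moody algebra of an affine Cartan matrix indexed by $I$, with Cartan subalgebra $\fh$, root lattice $\mathsf Q$ and null root $\delta$. Let $\fL$ be its quotient by the centre. The $\F$-algebra $U=U^+U^0U^-$ has generators $E_i,F_i$ ($i\in I$) and $t_\mu$ ($\mu\in\mathsf Q$). Together with $(t_\mu-1)/(q-1)$, they generate a Hopf $\cO$-subalgebra $U_\cO$, whose reduction is $U(\wh\fg)$.

Fix a Satake diagram $(X,\tau)$, and let $\theta=-w_X\tau$ on $\mathsf Q$. Let $\theta_q=\Ad(T_{X,\tau})\circ\omega\circ\tau$ be the automorphism of \cite[Sec.~6.7]{AV22}, where $T_{X,\tau}$ is a Cartan modification of Lusztig's operator for $w_X$. Let $H$ be generated by $E_j,F_j$ ($j\in X$) and $t_\mu$ ($\mu\in\mathsf Q^\theta$). Define $H^+$ by omitting the $F_j$, and set $H_\cO=H\cap U_\cO$ and $H^+_\cO=H^+\cap U_\cO$. The right coideal subalgebra $\cB$ is generated by $H$ and
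\[
B_i=F_i+\gamma_i\theta_q(F_i)+\sigma_it_{-\al_i}\qquad(i\notin X).
\]
Here, $(\gamma,\sigma)$ are admissible parameters as in \cite[Sec.~6.8]{AV22}. In particular, $\sigma_i=0$ unless $i\in\Ins=\{i\mid\theta\al_i=-\al_i\}$. We set $B_i=F_i$ for $i\in X$, and $\vartheta=\Ad(\gamma)\circ\theta_q^{-1}$.

Throughout, the parameters are \emph{specializable}: $\gamma_i\in\cO^\times$, $\sigma_i\in\cO$, and the reduction of $\vartheta$ is an involution, again denoted $\theta$. This includes the specializable parameters of \cite[Sec.~10]{Ko14}, which exist for every Satake diagram. Since $\theta\delta=-\delta$, we have $\fk=\wh\fg^\theta\simeq\fL^\theta$. By \cite[Lem.~2.8]{Ko14}, $\fk$ is generated by $\fg_X$, $\fh^\theta$ and $b_i=f_i+\theta(f_i)$ for $i\notin X$.

\subsection{Integral forms}
We grade $U$ and $\fL$ by $\deg\al_i=0$ for $i\in X$ and $\deg\al_i=1$ otherwise. Note that $\vartheta$ reverses the degree. For $a\in\F^\times$, let $\Sigma_a$ be the Hopf automorphism of $U$ acting by $a^n$ in degree $n$, and set $V(a)=\Sigma_a^*V$. Let $\fu\subset\fL$ be the part of negative degree and $\fl=\fu+\fg_X+\fh^\theta$.

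For $s=1$ or $0\neq s\in\fm$, let $\cB^s$ be the $\cO$-algebra generated by $H_\cO$ and the $sB_i$, $i\notin X$. Choose a set of words $J$ in the alphabet $I$ such that the monomials $F_J$ form a basis of $U^-_\cO$. Let $|J|$ be the number of letters of $J$ outside $X$.

\begin{lemma}\label{lem:forms}\hfill
\begin{enumerate}
\item We have $\cB^s=\bigoplus_JH^+_\cO\,s^{|J|}B_J=\cB\cap\Sigma_s^{-1}(U_\cO)$. A product of elements of $H_\cO$ and of $n$ generators $B_i$, $i\notin X$, lies in $\bigoplus_{|J|\leq n}H^+_\cO B_J$.
\item The map $\Sigma_s$ identifies the reduction of $\cB^s$ with $U(\fk)$ if $s=1$, and with $U(\fl)$ if $s\in\fm$.
\item The map $(\id\ot\Sigma_s)\Delta$ sends $\cB^s$ to $\cB^s\ot U_\cO$ and reduces to the usual coproduct.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Prop.~6.2]{Ko14}, the $B_J$ form a basis of $\cB$ over $H^+$. For $i\notin X$, we have $s\Sigma_s(B_i)=F_i+s^2\gamma_i\theta_q(F_i)+s\sigma_it_{-\al_i}\in F_i+U^+_\cO U^0_\cO$. Hence, $\Sigma_s(s^{|J|}B_J)$ equals $F_J$ plus shorter monomials with coefficients in $U^+_\cO U^0_\cO$. By the triangular decomposition of $U_\cO$, an element $\sum h_Js^{|J|}B_J$ with $h_J\in H^+$ lies in $\Sigma_s^{-1}(U_\cO)$ if and only if all $h_J$ lie in $H_\cO^+$. Its lowest homogeneous component has degree $-\max\{|J|\mid h_J\neq0\}$. This proves (i). Thus, $\Sigma_s(\cB^s)$ is the intersection of $U_\cO$ with a right coideal subalgebra. It is therefore saturated and a right coideal. Its reduction is the subalgebra of $U(\wh\fg)$ generated by the reductions of its generators, and (ii) and (iii) follow.
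\end{proof}

A $\cB$-module is \emph{specializable} if it has a $\cB^1$-stable lattice.

\subsection{Modules of type $\mathbf 1$}\label{ss:type1}
Let $i\in\Ins$. By Koornwinder \cite{Koo93}, $B_i$ is diagonalizable on the objects of $\cC$. Its eigenvalues there are the scalars
\begin{equation}\label{eq:eigen}
\tfrac12\sigma_i(q_i^m+q_i^{-m})+\kappa_i[m]_{q_i}\quad(m\in\Z),
\qquad\text{where }\kappa_i^2=\tfrac14\sigma_i^2(q_i-q_i^{-1})^2-\gamma_i .
\end{equation}
They lie in $\cO$ and are pairwise distinct modulo $\fm$.

\begin{definition}
A $\cB$-module is \emph{of type $\mathbf 1$} if the $t_\mu$ ($\mu\in\mathsf Q^\theta$) are diagonalizable with eigenvalues in $q^\Z$, and the $B_i$ ($i\in\Ins$) are diagonalizable with eigenvalues of the form \eqref{eq:eigen}.
\end{definition}

This class contains the restrictions of objects of $\cC$ and is stable under subquotients. It is stable under tensoring with $\cC$, since $\Delta(B_i)\in\F[B_i]\ot U$ for $i\in\Ins$. On a module of type $\mathbf 1$, each of the elements $(t_\mu-1)/(q-1)$ and $B_i$ above satisfies a monic polynomial over $\cO$ whose reduction has simple roots.

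\subsection{The loop algebra near a point}\label{ss:local}
The centroid of $\fL$ is $\C[z^{\pm1}]$, where $z$ has some degree $m>0$. The fibres of $\fL$ over the points $x\in\C^\times$, as well as its generic fibre, are simple Lie algebras. Write $z=xe^{mu}$ near $x$. The degree derivation $d$ of $\fL$ is a connection covering $\partial_u$. Its flat sections on the formal disc form a Lie algebra $\fg_x$, isomorphic to the fibre, and the completion of $\fL$ at $x$ is $\fg_x[[u]]$.

As $\theta d=-d\theta$, the involution $\theta$ acts on $\C^\times$ by an inversion, with two fixed points $x_\pm$. It maps $\fg_x[[u]]$ to $\fg_{\theta x}[[u]]$ by an isomorphism $\fg_x\to\fg_{\theta x}$ combined with $u\mapsto-u$. Let $\theta_\pm$ be the resulting involutions of $\fg_{x_\pm}$. By a \emph{node} we mean a node of the Dynkin diagram of some $\fg_x$. The nodes are permuted by $\theta$.

\subsection{Fundamental modules}
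Let $V_y$, $y\in\cY$, be the fundamental modules of $U$, and write $V_y(a)=V_{y\cdot a}$. For a finite multiset $P$ in $\cY$, set $W(P)=\bigotimes_{y\in P}V_y$, in any order. Let $\cY^0$ be the set of $y$ such that $V_y$ has a $U_\cO$-lattice. We use the following standard facts, see \cite{CP95,CP98,FR99,FM01,He10} for (F1) and \cite{Ka02,CP01,CFS08} for (F2).
\begin{enumerate}[label=(F\arabic*)]
\item The irreducible objects $L(P)$ of $\cC$ are labelled by the finite multisets $P$ in $\cY$, and $K_0(\cC)$ is the polynomial ring on the $[V_y]$. The module $L(P)$ occurs once in $W(P)$, and the other composition factors $L(P')$ have lower highest weight. If $P\subset\cY^0$, then $P'\subset\cY^0$.
\item We have $\cY=\cY^0\cdot\F^\times$, and for $y\in\cY^0$ we have $y\cdot a\in\cY^0$ if and only if $a\in\cO^\times$. For $y\in\cY^0$, the action of $\fL$ on $\ol V_y$ factors through a single $\fg_x[[u]]$. As a $\fg_x$-module, $\ol V_y$ is the sum of the fundamental representation at a node $\bar y$ and of representations of lower highest weight. The map $y\mapsto\bar y$ is a bijection from $\cY^0/(1+\fm)$ to the set of nodes.
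\end{enumerate}

\subsection{The involution induced by the K-matrix}

\begin{proposition}\label{prop:K}
For every $V\in\cC$, the $\cB$-modules $V$ and $\vartheta^*V$ have the same composition factors. There is an involution $\iota$ of $\cY$ such that $\vartheta^*V_y\simeq V_{\iota y}$. It satisfies $\iota(y\cdot a)=\iota(y)\cdot a^{-1}$, it preserves $\cY^0$, and $\ol{\iota y}=\theta\bar y$.
\end{proposition}

\begin{proof}
By \cite[Sec.~8.3]{AV22}, there is a series $\Upsilon=\sum_{\theta\mu=-\mu}\Upsilon_\mu$, with $\Upsilon_\mu\in U^+_\mu$ and $\Upsilon_0=1$, such that $\Upsilon b=\vartheta(b)\Upsilon$ for all $b\in\cB$. Only finitely many $\Upsilon_\mu$ of each degree act non-trivially on $V$. Thus, for a variable $w$, the element $\Sigma_w(\Upsilon)$ acts on $V$ by a power series with constant term $1$. It follows that the Laurent polynomials $\mathsf{tr}_V\Sigma_w(b)$ and $\mathsf{tr}_V\Sigma_w(\vartheta b)$ agree. Setting $w=1$ proves the first claim.

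As $T_{X,\tau}$ acts on objects of $\cC$, we have $\vartheta^*V\simeq\psi^*V$ with $\psi=\Ad(\gamma)\omega\tau$. Now, $\psi^2$ is given by a character of $\mathsf Q$ which is trivial on $\delta$, so that $(\psi^2)^*V\simeq V$. On the lattice of level zero weights, $\psi$ acts by $-\tau$, which permutes the Weyl chambers and hence the Weyl group orbits of the fundamental weights. So $\psi^*$ permutes the fundamental modules. The remaining claims hold because $\vartheta$ reverses the degree, preserves $U_\cO$ and reduces to $\theta$.
\end{proof}

Let $\cP$ and $\cP^0$ be the sets of finite multisets in $\cY/\iota$ and $\cY^0/\iota$. By (F1) and Proposition \ref{prop:K}, the composition factors of the $\cB$-module $W(P)$ are well defined for $P\in\cP$.

\section{Twisted current algebras}\label{s:classical}

In this section, we work at $q=1$. We study the weights of maximal norm in finite-dimensional $\fk$-modules.

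\subsection{Finite-dimensional quotients}\label{ss:quot}

\begin{lemma}\label{lem:ideals}
A non-zero ideal of $\fL$, resp.\ of $\fk$, contains $f\fL$, resp.\ $f\fk$, for some non-zero $\theta$-invariant $f\in\C[z^{\pm1}]$. An ideal of $\fl$ which meets $\fu$ non-trivially contains $z^{-n}f\fu$ for some $n\geq0$ and some $f\in\C[z^{-1}]$ with constant term $1$. For such $n$ and $f$,
\begin{equation}\label{eq:CRT}
\fl/z^{-n}f\fu\;\simeq\;\fl/z^{-n}\fu\;\oplus\;\fL/f\fL .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be one of $\fL,\fk,\fu$. It is finitely generated and torsion-free over $\C[z^{\pm1}]$, $\C[z^{\pm1}]^\theta$ or $\C[z^{-1}]$, respectively, and its generic fibre is simple. If $\mathfrak i$ is a non-zero ideal, then $[\mathfrak i,\mathfrak a]$ is a non-zero ideal which is also a submodule. Its quotient is therefore torsion. The isomorphism \eqref{eq:CRT} is the Chinese remainder theorem.
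\end{proof}

For a finite $\theta$-stable set $Z\subset\C^\times$ containing $x_\pm$, set
\[
\fg=\bigoplus_{x\in Z}\fg_x,\qquad\fp=\fg[[u]]^\theta,\qquad\fp_{>0}=(u\fg[[u]])^\theta .
\]
By the lemma, any finite-dimensional $\fk$-module is a $\fp$-module for $Z$ large enough, and $\fk$ and $\fp$ have the same image. Finite-dimensional $\fp$-modules are always understood to factor through $\fg[u]/(u^N)$ for some $N$. The root decomposition below shows that $[\fp,\fp_{>0}]=\fp_{>0}$. Hence, $\fp_{>0}$ acts by zero on irreducible modules (cf.\ \cite{NSS12,Wa25}). As $\fg_x[[u]]$ is perfect, it suffices to choose $Z$ large enough for the composition factors. Enlarging $Z$ affects none of the notions below.

\subsection{Chambers and walls}\label{ss:chambers}
Let $\ft$ be a Cartan subalgebra of $\fg^\theta$. Its centralizer is a Cartan subalgebra of $\fg$, and \emph{root} means a root of $\fg$ with respect to the latter. We identify $\ft^*_{\mathbb R}$ with the $\theta$-fixed part of the real span of the roots, normed by the Killing form. Let $\Lambda\subset\ft^*_{\mathbb R}$ be the restriction of the weight lattice. If $G$ is the simply connected group of $\fg$, then $\Lambda$ is the character lattice of a maximal torus of the connected group $G^\theta$.

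A root is \emph{noncompact} if $\theta$ acts by $-1$ on its root space. Every other root restricts to a root of $\fg^\theta$. The sum of two noncompact roots is never noncompact.

A \emph{chamber} is a component of the complement of the root hyperplanes in $\ft^*_{\mathbb R}$. A chamber $C$ defines a $\theta$-stable system of simple roots. Its closure $\ol C$ is spanned by the restricted fundamental weights $\varpi_j^C$, where $j$ runs over the $\theta$-orbits of nodes of $\fg$. These form a basis of $\Lambda$. For a tuple $\bn=(n_j)$ of non-negative integers, set $\la^C(\bn)=\sum_jn_j\varpi_j^C$. Its norm does not depend on $C$.

For $P\in\cP^0$, let $n_j$ be the number of elements of $P$ which reduce to $j$. We then write $P\in\cP_\bn$. By (F2), every weight of $\ol{W(P)}$ is obtained from $\la^C(\bn)$ by subtracting restrictions of $C$-positive roots. Therefore,
\begin{equation}\label{eq:extremal}
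\parbox{0.8\textwidth}{$\la^C(\bn)$ is a weight of $\ol{W(P)}$ of multiplicity one, and every other weight of $\ol{W(P)}$ in $\ol C$ has smaller norm.}
\end{equation}

Let $\sD$ be an open dominant cone for $\fg^\theta$, and $\Ch$ the set of chambers contained in $\sD$. Noncompact roots occur only in $\fg_{x_\pm}$, so that $\Ch=\Ch_+\times\Ch_-$. A \emph{wall} is a root hyperplane which meets $\sD$. It is orthogonal to a noncompact root $\be$, and we denote it by $\be$ as well. For a set $\cA$ of walls, an \emph{$\cA$-region} is a component of the complement in $\sD$ of the walls in $\cA$. Fix $C_0\in\Ch$. Let $\Sep(C)$ be the set of walls separating $C$ from $C_0$, and $\Des(C)$ the subset of those which bound $C$.

\begin{lemma}\label{lem:walls}\hfill
\begin{enumerate}
\item Let $C,C'\in\Ch$ be adjacent along a wall $\be$, and let $j$ be the $\theta$-fixed node of the corresponding simple root. Then $j=j(\be)$ and the pair $\{\varpi_j^C,\varpi_j^{C'}\}$ depend only on $\be$.
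\item Every $\cA$-region contains a unique chamber $C$ with $\Des(C)\subset\cA$. It satisfies $\Sep(C)\subset\Sep(C')$ for all $C'$ in the region.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The roots vanishing at a point of $\sD$ are noncompact, so that no two of them add up to a root. Thus, walls which meet inside $\sD$ are orthogonal. As $\be^\perp\cap\sD$ is convex, any two pairs $(C,C')$ are connected by successive reflections in walls which bound both chambers and are orthogonal to $\be$. Such a reflection fixes $\be$, $\varpi_j^C$ and $\varpi_j^{C'}$.

(ii) A chamber of the region with $|\Sep(C)|$ minimal has $\Des(C)\subset\cA$. Conversely, let $\Des(C)\subset\cA$ and let $C'$ be in the same region. Suppose that some root $\be$ is positive on $C$ and negative on both $C_0$ and $C'$, and choose it of minimal $C$-height. It is not $C$-simple, since otherwise it would be a wall in $\cA$ separating $C$ from $C'$. So $\be$ is a sum of two $C$-positive roots. As $\be$ is noncompact, one summand is not, and is therefore positive on all of $\sD$. The other summand contradicts minimality. Hence $\Sep(C)\subset\Sep(C')$, which also gives uniqueness.
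\end{proof}

\subsection{Bounded quotients}
A finite-dimensional quotient $\ol R$ of $U(\fp)$ is \emph{$r$-bounded} if $\ft$ acts semisimply on it by left multiplication, with weights in $\Lambda$ of norm at most $r$. It then contains weight idempotents $1_\nu$, and $1_\nu=0$ for $|\nu|>r$.

\begin{lemma}\label{lem:ss}
Let $\ol R$ be a finite-dimensional quotient of $U(\fk)$ in which the elements of $\fh^\theta$ and the $b_i$, $i\in\Ins$, are semisimple. If the weights of all irreducible $\ol R$-modules lie in $\Lambda$ and have norm at most $r$, then $\ol R$ is $r$-bounded.
\end{lemma}

\begin{proof}
Let $\rho$ be the left regular representation. For $h\in\ft$, the nilpotent part $\varepsilon(h)$ of $\rho(h)$ commutes with $\rho(\fp)$, since $\ad\,h$ is semisimple. It is linear in $h$ and vanishes for $h\in[\fg^\theta,\fg^\theta]$. So $\varepsilon$ extends to a linear map on $\fp$ vanishing on $[\fp,\fp]$, and $\rho-\varepsilon$ is a representation. The latter integrates to the algebraic group $G(\C[u]/(u^N))^\theta$, and therefore sends semisimple elements to semisimple operators. The elements of $\fh^\theta$ and the $b_i$, $i\in\Ins$, are semisimple in the Lie algebra of this group. By the hypothesis, $\varepsilon$ vanishes on them.

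These elements span $\fk/[\fk,\fk]$. Indeed, $\fg_X$ is perfect, and for $i\notin X\cup\Ins$ the generator $b_i$ has non-zero $\fh^\theta$-weight. Hence $\varepsilon=0$.
\end{proof}

Let $\ol R$ be $r$-bounded and $|\la|=|\la'|=r$. An element of $\fp$ of weight $\al\neq0$ annihilates $1_\la$ from the left if $(\la,\al)\geq0$. It annihilates $1_{\la'}$ from the right if $(\la',\al)\leq0$. Set
\[
\Psi(\la,\la')=\{\al\text{ a root}\mid(\la,\al)>0>(\la',\al)\},
\]
and let $\fp_0$ be the zero weight space of $\fp$, which is abelian. By the PBW theorem,
\begin{equation}\label{eq:PBW}
\parbox{0.8\textwidth}{$1_{\la'}\ol R1_\la$ is spanned by elements $1_{\la'}\,a\,a_0\,1_\la$, where $a_0\in U(\fp_0)$ and $a$ is a product of elements of $\fp$ with weights in $-\Psi(\la,\la')$.}
\end{equation}

\subsection{The corner algebra}
Fix a chamber $C$, and a node in every $\theta$-orbit $j$. Let $e,h,f$ be the Chevalley generators of $\fg$ at this node. Define $p_j(w)=\sum_mp_{j,m}w^m\in U(\fp_0)[[w]]$ by
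\[
p_j(w)=\begin{cases}
\exp\big(h\log(1+wu^2)\big)&\text{if }|j|=1,\\
\exp\big(h\log(1+wu)+\theta(h)\log(1-wu)\big)&\text{if }|j|=2.
\end{cases}
\]
The next result holds for any involution of any semisimple Lie algebra $\fg$.

\begin{proposition}\label{prop:corner}
Let $\ol R$ be $r$-bounded and let $\la=\la^C(\bn)$ have norm $r$. The algebra $1_\la\ol R1_\la$ is generated by the commuting nilpotent elements $p_{j,m}1_\la$ with $1\leq m\leq n_j$. If the simple root at $j$ is noncompact and $n=n_j$, then $(ue)^n(uf)^n1_\la=(n!)^2p_{j,n}1_\la$.
\end{proposition}

\begin{proof}
By \eqref{eq:PBW}, the algebra is generated by $\fp_0$, hence by all the $p_{j,m}1_\la$. These are nilpotent for $m\geq1$, as $\fp_{>0}$ maps to the radical. It remains to show that $p_j(w)1_\la$ has degree at most $n_j$. Choose $a,b\in\fp$ as follows.
\[
\begin{array}{lll}
|j|=1,\ \theta e=e:&a=e,&b=u^2f;\\
|j|=1,\ \theta e=-e:&a=ue,&b=uf;\\
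|j|=2,\text{ nodes not joined}:&a=e+\theta e,&b=u(f-\theta f);\\
|j|=2,\text{ nodes joined}:&a=e+\theta e,&b=2u[\theta f,f].
\end{array}
\]
In the formal group of $\fp$, the element $e^ae^{wb}e^{-a}=\exp(w\,e^{\ad a}b)$ has a unique Gauss decomposition. Its middle factor is $p_j(w)$, as one checks on the leading principal minors of $e^ae^{wb}$ in $SL_2$, $SL_2\times SL_2$ or $SL_3$. For instance, in the last case $a=E_{12}+E_{23}$ and $b=2uE_{31}$, and the minors are $1+wu$ and $1-wu$. Thus,
\[
1_\la\,e^ae^{wb}\,1_\la=p_j(w)1_\la .
\]
In every case, $b$ has weight $-\al$ with $\la(\al^\vee)=n_j$. For $m>n_j$, we have $|\la-m\al|>r$, so that $b^m1_\la=0$. Both claims follow.
\end{proof}

\subsection{Convexity}

\begin{proposition}\label{prop:convex}
Let $\ol R$ be $r$-bounded and let $\la,\la'\in\ol\sD$ have norm $r$. Let $C\in\Ch$ with $\la\in\ol C$, and let $\be\in\Psi(\la,\la')$ be $C$-simple. If $1_{s_\be\la}=0$, then $1_{\la'}\ol R1_\la=0$.
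\end{proposition}

\begin{proof}
The roots in $\Psi=\Psi(\la,\la')$ change sign on $\ol\sD$ and are therefore noncompact. In particular, no two of them add up to a root. So the factors in \eqref{eq:PBW} are the commuting elements $u^mf_\al$, with $\al\in\Psi$ and $m\geq1$ odd.

\emph{Step 1.} Let $\eta\in\Psi$ satisfy $\al(\eta^\vee)\leq1$ for all $\al\in\Psi\setminus\{\eta\}$. Set $\sff=uf_\eta$, $n=\la(\eta^\vee)$ and $n'=-\la'(\eta^\vee)$. We claim that $\sff^n1_\la=0$ implies $1_{\la'}\ol R1_\la=0$.

Consider the $\fsl_2$-triple $(u^{-1}e_\eta,h_\eta,\sff)$ in $\fg((u))^\theta$. Every factor $u^mf_\al\neq\sff$ is a lowest weight vector, and generates a module contained in $\fp$. Indeed, this module has dimension at most $2$ if $\al\neq\eta$, while $m\geq3$ if $\al=\eta$. These modules generate a subalgebra $T\subset U(\fp)$ on which $\fsl_2$ acts locally finitely.

Let $v$ and $v'$ be highest weight vectors of the irreducible $\fsl_2$-modules $V_{n-1}$ and $V_{n'}$. We have $\sff^n1_\la=0$ and, by boundedness, $1_{\la'}\sff^{n'+1}=0$. Thus, there is a linear map
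\[
V_{n'}\ot T\ot V_{n-1}\to\ol R,\qquad
\sff^kv'\ot a\ot\sff^lv\mapsto(-1)^k\,1_{\la'}\sff^ka\,\sff^l1_\la\qquad(k,l\geq0),
\]
and it vanishes on the image of $\sff$. If $a$ is a weight vector and $1_{\la'}a\sff^l1_\la\neq0$, then $a$ has $h_\eta$-weight $2l-n-n'$. So $v'\ot a\ot\sff^lv$ has weight $-1$. But in a locally finite $\fsl_2$-module, vectors of negative weight lie in the image of $\sff$. Hence $1_{\la'}T\sff^l1_\la=0$ for all $l$, and the claim follows from \eqref{eq:PBW}.

\emph{Step 2.} If $\eta=\be$ satisfies the hypothesis of Step 1, we are done. Otherwise, there is $\eta\in\Psi\setminus\{\be\}$ with $\eta(\be^\vee)\geq2$. It is a long root, so that Step 1 applies to it. We must show that $\sff^n1_\la=0$.

Set $k=\la(\be^\vee)$ and $\zeta=\eta-\be=-s_\eta\be$. This is a root, and $e_\zeta,f_\zeta\in\fg^\theta$. We have $(s_\eta\la)(\zeta^\vee)=-k$ and $f_\zeta1_{s_\eta\la}=0$, so that $f_\zeta^ke_\zeta^k1_{s_\eta\la}$ is a non-zero multiple of $1_{s_\eta\la}$. It therefore suffices to prove that $e_\zeta^k\sff^n1_\la=0$. This element has left weight
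\[
\la''=s_\eta s_\be\la=\la-k\be-(n-k)\eta .
\]
The roots $\be$ and $\al=s_\be\eta$ are $C$-positive and form a base of a subsystem of type $\mathsf B_2$ or $\mathsf G_2$. Since $\la''=s_\be s_\al\la$, the only roots of this subsystem which can lie in $\Psi(\la,\la'')$ are $\be$ and $\eta$. We apply \eqref{eq:PBW} to the corresponding subalgebra of $\fp$. In each resulting monomial, the factors commute and exactly $k$ of them have weight $-\be$. Letting these act first, we see that it factors through $1_{s_\be\la}=0$.
\end{proof}

\section{Specializable modules}\label{s:deform}

In this section, we deform the results of Section \ref{s:classical}. The \emph{weights} of a specializable $\cB$-module $M$ are the $\ft$-weights of the composition factors of $\ol M$. We call $M$ \emph{integral} if they lie in $\Lambda$. For $P\in\cP^0$, the subquotients of $W(P)$ are specializable, integral and of type $\mathbf 1$.

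\begin{definition}
For $P\in\cP_\bn$ and $C\in\Ch$, let $M(P,C)$ be the unique composition factor of the $\cB$-module $W(P)$ which has $\la^C(\bn)$ as a weight, see \eqref{eq:extremal}.
\end{definition}

\subsection{A lifting lemma}\label{ss:lift}
Let $R^\circ$ be an $\fo$-algebra and $\cK$ a two-sided ideal containing $\pi$. Set
\[
R=\varprojlim R^\circ/\cK^n,\qquad\ol R_n=R^\circ/(\cK^n+\pi R^\circ),\qquad\ol R=\varprojlim\ol R_n .
\]
The map $R\to\ol R$ is open and surjective. Its kernel is the closure of $\pi R$, so that idempotents lift. Let $e\in R$ be an idempotent, $A=eRe$ and $\ol A=\bar e\ol R\bar e$.

\begin{lemma}\label{lem:lift}
Let $T$ be a product of $\pi$-adically complete torsion-free $\fo$-modules, with the product topology. If a continuous $\fo$-linear map $\phi:A^k\to T$ induces a homeomorphism $\ol A{}^k\to T/\pi T$, then $\phi$ is bijective.
\end{lemma}

\begin{proof}
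Surjectivity follows by successive approximation. Let $\phi(a)=0$, and suppose that $a=\lim_m\pi^na_m$. Then $\phi(a_m)\to0$, hence $\bar a_m\to0$. So $a_m$ differs from an element of $\pi A^k$ by a null sequence, and $a$ lies in the closure of $\pi^{n+1}A^k$. By induction this holds for all $n$, and $a=0$.
\end{proof}

\subsection{The universal family}\label{ss:family}
Fix $\bn$. For every orbit $j$, choose $y_j\in\cY^0$ which reduces to the chosen node of $j$. If $|j|=1$, then $\iota y_j=y_j\cdot a$ with $a\in1+\fm$. Replacing $y_j$ by $y_j\cdot a^{1/2}$, we arrange that $\iota y_j=y_j$. Let $S=\fo[[v_{j,k}]]$, where $1\leq k\leq n_j$. Choosing lattices, we obtain a free $S$-module with an action of $U_\fo$,
\[
\WW=\bigotimes_{j,k}V_{y_j}\big(\exp v_{j,k}\big).
\]
Let $\Gamma$ be the group generated by the permutations of the $v_{j,k}$ for each $j$, and by their sign changes when $|j|=1$. Specializing the variables in $\fm$ yields the modules $W(P)$, and identifies $\cP_\bn$ with the set of $\Gamma$-orbits of such specializations. By (F1) and Proposition \ref{prop:K},
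\begin{equation}\label{eq:trace}
\mathsf{tr}_\WW(b)\in S^\Gamma\qquad\text{for all }b\in\cB^1_\fo .
\end{equation}
By Section \ref{ss:local}, the shift by $\exp v$ reduces to the substitution $u\mapsto u+v$. The weight space of $\ol\WW$ of weight $\la^C(\bn)$ is free of rank one over $\ol S$, and $p_j(w)$ acts on it by
\begin{equation}\label{eq:eval}
\prod_k(1+wv_{j,k}^2)\quad\text{if }|j|=1,\qquad\qquad\prod_k(1+wv_{j,k})\quad\text{if }|j|=2 .
\end{equation}

\subsection{Exhaustion}
The weights of a specializable module are invariant under the Weyl group of $\fg^\theta$. If the module is integral, it therefore has a weight of maximal norm of the form $\la^C(\bn)$ with $C\in\Ch$.

\begin{theorem}\label{thm:exhaust}
Let $M$ be irreducible, specializable, integral and of type $\mathbf 1$. Let $\la=\la^C(\bn)$, with $C\in\Ch$, be a weight of $M$ of maximal norm. Then $M\simeq M(P,C)$ for a unique $P\in\cP_\bn$.
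\end{theorem}

\begin{proof}
Let $M_\fo$ be a lattice and $R^\circ$ the image of $\cB^1_\fo$ in $\End(M_\fo)\times\End_S(\WW)$. Let $\cK$ be the annihilator of $\ol M\oplus(\WW\ot_S\C)$. Then $R$ acts continuously on $M_\fo$, on $\WW$, and on all subquotients of specializations of $\WW$. Isomorphisms of $\cB$-modules between such subquotients and $M$ are $R$-linear.

As $R^\circ$ is finitely generated, each $\ol R_n$ is a finite-dimensional quotient of $U(\fk)$. Its irreducible modules are the composition factors of $\ol M\oplus(\WW\ot_S\C)$. By Section \ref{ss:type1}, \eqref{eq:extremal} and Lemma \ref{lem:ss}, it is $|\la|$-bounded. Lift $1_\la\in\ol R$ to an idempotent $e\in R$.

The $S$-module $e\WW$ is free of rank one, so that $A=eRe$ acts on it by a homomorphism $\phi:A\to S$. Since $\phi(a)=\mathsf{tr}_\WW(a)$, it takes values in $S^\Gamma$ by \eqref{eq:trace}. By Proposition \ref{prop:corner}, there is a continuous homomorphism with dense image
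\[
\C[[\,p_{j,m}\mid1\leq m\leq n_j\,]]\longrightarrow\ol A .
\]
By \eqref{eq:eval}, its composition with $\bar\phi$ is an isomorphism onto $\ol S{}^\Gamma$. Having a continuous left inverse, it has closed image. Thus $\bar\phi:\ol A\to\ol S{}^\Gamma$ is a homeomorphism, and Lemma \ref{lem:lift} gives
\[
\phi:A\xrightarrow{\ \sim\ }S^\Gamma .
\]

An irreducible module $M'$ over $R\ot_\fo\F$ with $eM'\neq0$ is determined by the irreducible $A\ot_\fo\F$-module $eM'$. In particular, $eM$ is a continuous character of $S^\Gamma$. It is therefore the evaluation at a unique $P\in\cP_\bn$. On the other hand, for every $P'\in\cP_\bn$, the algebra $A$ acts on $eM(P',C)\simeq eW(P')$ by evaluation at $P'$. The result follows.
\end{proof}

\subsection{Crossing a wall}

\begin{proposition}\label{prop:wall}
For every wall $\be$, there is a unique $o_\be\in\cY^0/\iota$, reducing to $j(\be)$, with the following property. If $C,C'\in\Ch$ are adjacent along $\be$ and $P\in\cP^0$, then
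\[
M(P,C)\simeq M(P,C')\quad\Longleftrightarrow\quad o_\be\notin P .
\]
\end{proposition}

\begin{proof}
Let $\be$ be $C$-positive, $j=j(\be)$, $P\in\cP_\bn$ and $n=n_j$. Set $\la=\la^C(\bn)$ and $\la'=\la^{C'}(\bn)=\la-n\be$. If $n=0$, the two modules coincide, so assume that $n>0$. We take $R$ and $\phi$ as in the previous proof, omitting $M$. Let $e,e'$ be idempotents lifting $1_\la,1_{\la'}$. Choose $a\in e'Re$ and $b\in eRe'$ lifting $(uf_\be)^n1_\la$ and $(ue_\be)^n1_{\la'}$. If $\phi(ba)$ does not vanish at $P$, then $e'M(P,C)\neq0$, so that $M(P,C)\simeq M(P,C')$.

Suppose first that $P$ has a single element, so that $S=\fo[[v]]$. In suitable bases of $e\WW$ and $e'\WW$, the elements $a$ and $b$ act by series $a(v),b(v)\equiv v$ modulo $\pi$. Their product is even. By Weierstrass preparation, they equal $v-c$ and $v+c$ up to units, for some $c\in\pi\fo$. For any $a'\in e'Re$, the series $b(v)a'(v)$ is even and divisible by $v+c$. It is then divisible by $v^2-c^2$, also if $c=0$, and so $a'(c)=0$. Thus, $e'Re$ acts by zero on $V_y$, where $y=y_j\cdot\exp c$. The weights $\varpi_j^C$ and $\varpi_j^{C'}$ therefore belong to different composition factors of $V_y$. For $v\neq\pm c$ they belong to the same one. Let $o_\be$ be the orbit of $y$. By Lemma \ref{lem:walls}(i), it depends only on $\be$.

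Now let $P$ be arbitrary. If $o_\be\in P$, we may take $W(P)=V_y\ot W'$. Some $\cB$-submodule $N\subset V_y$ has exactly one of the weights $\varpi_j^C,\varpi_j^{C'}$. In $\ol{W(P)}$, the weight $\la$ arises only as the sum of the $C$-highest weights of the factors, and similarly for $\la'$ and $C'$. Hence, the submodule $N\ot W'$ has exactly one of the weights $\la,\la'$, and $M(P,C)\not\simeq M(P,C')$.

It follows that $\phi(ba)\in S^\Gamma$ vanishes whenever some $v_{j,k}$ equals $\pm c$. So it is divisible by $\prod_k(v_{j,k}^2-c^2)$. By Proposition \ref{prop:corner} and \eqref{eq:eval}, it reduces to $(n!)^2\prod_kv_{j,k}^2$, so that the quotient is a unit. Thus, $\phi(ba)$ does not vanish at $P$ if $o_\be\notin P$.
\end{proof}

\subsection{Isomorphisms}
For $P\in\cP$, let $\cA(P)$ be the set of walls $\be$ with $o_\be\in P$.

\begin{theorem}\label{thm:iso}
Let $P,P'\in\cP^0$ and $C,C'\in\Ch$. Then $M(P,C)\simeq M(P',C')$ if and only if $P=P'$ and $C,C'$ lie in the same $\cA(P)$-region.
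\end{theorem}

\begin{proof}
Regions are convex, so the condition is sufficient by Proposition \ref{prop:wall}. Conversely, let $M\simeq M(P,C)\simeq M(P',C')$, with $P\in\cP_\bn$ and $P'\in\cP_{\bn'}$. Both $\la^C(\bn)$ and $\la^{C'}(\bn')$ are weights of $M$ of maximal norm. Applying \eqref{eq:extremal} to $W(P')$ and $C$ gives $\bn=\bn'$. Then $M\simeq M(P',C)$, and $P=P'$ by Theorem \ref{thm:exhaust}.

Set $\la=\la^C(\bn)$ and $\la'=\la^{C'}(\bn)$. If $\la=\la'$, every wall $\be$ between $C$ and $C'$ contains $\la$. Then $n_{j(\be)}=0$, and $\be\notin\cA(P)$. In general, we use descending induction on $(\la,\la')$.

Let $\la\neq\la'$. By the case just treated, we may assume that $\ol C$ contains $\la+\epsilon\la'$ for all small $\epsilon>0$. As $\la'\notin\ol C$, some $C$-simple root $\be$ has $(\la',\be)<0$, and then $(\la,\be)>0$. Let $R$ be the image of $\cB^1_\fo$ in $\End(M_\fo)$. Its reduction is $|\la|$-bounded by Lemma \ref{lem:ss}. Since $M$ is irreducible, the direct summand $e'Re$ of $R$ is non-zero, and so is its reduction $1_{\la'}\ol R1_\la$. By Proposition \ref{prop:convex}, $s_\be\la$ is a weight of $M$. Thus $M\simeq M(P,s_\be C)$, and $\be\notin\cA(P)$ by Proposition \ref{prop:wall}. As $(s_\be\la,\la')>(\la,\la')$, we conclude by induction.
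\end{proof}

\section{The classification}\label{s:main}

In this section, we remove the assumption of specializability and prove the main results. Set $\cY^+=\cY^0\cdot(\fm\setminus\{0\})$. By (F2) and Proposition \ref{prop:K}, every $\iota$-orbit outside $\cY^0$ has exactly one element in $\cY^+$. Thus, every $P\in\cP$ is uniquely a sum $P^0+P^+$, with $P^0\in\cP^0$ and $P^+$ a multiset in $\cY^+$.

\subsection{Spectral parameters vanishing at $q=1$}
Let $0\neq s\in\fm$. A $\cB$-module is \emph{$s$-nilpotent} if it has a $\cB^s$-lattice on whose reduction $\fu$ acts nilpotently. For instance, this holds if it has a $\cB^{s'}$-lattice with $s/s'\in\fm$.

\begin{lemma}\label{lem:decouple}
Let $M$ be $s$-nilpotent and let $V\in\cC$ have a $U_\cO$-lattice. The image of $\cB$ in $\End(M\ot V(s))$ is the tensor product of the images of $\cB$ in $\End(M)$ and of $U$ in $\End(V)$.
\end{lemma}

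\begin{proof}
Let $E$ and $E'$ be the images of $\cB^s_\fo$ and $U_\fo$, which are free of finite rank over $\fo$. The irreducible $\ol E$-modules are the composition factors of $\ol M$. So $\fu$ maps to the radical of $\ol E$. As $\fu$ is generated in degree $-1$, the algebra $\ol E$ is a quotient of $U(\fl/z^{-n}\fu)$ for some $n$. By Lemma \ref{lem:ideals}, $\ol{E'}$ is a quotient of some $U(\fL/f\fL)$. By Lemma \ref{lem:forms} and \eqref{eq:CRT}, the map $\cB^s_\fo\to E\ot E'$ is surjective modulo $\pi$, hence surjective.
\end{proof}

\begin{proposition}\label{prop:plus}
Let $M$ be irreducible and specializable, and let $P^+$ be a multiset in $\cY^+$. Then $M\ot L(P^+)$ is irreducible, and it determines $M$ and $P^+$.
\end{proposition}

\begin{proof}
Write $P^+=P_1+\dots+P_k$, where $P_i\subset\cY^0\cdot s_i$ and the valuations of the $s_i$ increase strictly. By Lemma \ref{lem:forms}(iii), $M\ot L(P_1)\ot\cdots\ot L(P_i)$ has a $\cB^{s_i}$-lattice, and is therefore $s_{i+1}$-nilpotent. By Lemma \ref{lem:decouple} and induction, it is irreducible. In particular, $\bigotimes_iL(P_i)$ is irreducible and equals $L(P^+)$. Given two pairs $(M,P^+)$, we apply the same argument to the direct sums of the corresponding factors. It shows that the two products are isomorphic only if the factors are.
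\end{proof}

\subsection{The main theorem}
For $P\in\cP$ and $C\in\Ch$, set
\[
M(P,C)=M(P^0,C)\ot L(P^+)\qquad\text{and}\qquad P_C=\{o_\be\mid\be\in\Des(C)\}\in\cP^0 .
\]
The $o_\be$, $\be\in\Des(C)$, are distinct, since they reduce to distinct nodes.

\begin{theorem}\label{thm:main}\hfill
\begin{enumerate}
\item The irreducible objects of $\cC_\theta$ are the modules $M(P,C)$, with $P\in\cP$ and $C\in\Ch$.
\item We have $M(P,C)\simeq M(P',C')$ if and only if $P=P'$ and no wall $\be$ with $o_\be\in P$ separates $C$ from $C'$.
\item The assignment $(Q,C)\mapsto M(P_C+Q,C)$ is a bijection from $\cP\times\Ch_+\times\Ch_-$ to the set of isomorphism classes of irreducible objects of $\cC_\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
By (F1) and Proposition \ref{prop:K}, the irreducible objects of $\cC_\theta$ are the composition factors of the modules $W(P^0)\ot W(P^+)$. By (F1) and the proof of Proposition \ref{prop:plus}, the composition factors of the $U$-module $W(P^+)$ are again labelled by multisets in $\cY^+$. So (i) follows from Theorem \ref{thm:exhaust} and Proposition \ref{prop:plus}, and (ii) from Theorem \ref{thm:iso} and Proposition \ref{prop:plus}. The condition $\Des(C)\subset\cA(P)$ is equivalent to $P_C\subset P$. Hence, (iii) follows from Lemma \ref{lem:walls}(ii).
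\end{proof}

\subsection{The Grothendieck group}
By Proposition \ref{prop:K}, the trivial module is annihilated by the ideal $\mathcal I\subset K_0(\cC)$ generated by the $[V_y]-[V_{\iota y}]$. The quotient $K_0(\cC)/\mathcal I$ is a polynomial ring, with basis $[W(Q)]$, $Q\in\cP$.

\begin{theorem}\label{thm:K0}
The group $K_0(\cC_\theta)$ is a free module over $K_0(\cC)/\mathcal I$, with basis given by the modules $M_C=M(P_C,C)$, $C\in\Ch$. In particular, the kernel of the restriction map $K_0(\cC)\to K_0(\cC_\theta)$ is $\mathcal I$.
\end{theorem}

\begin{proof}
Choose a representative in $\cY^0\sqcup\cY^+$ of each $\iota$-orbit, so that $W(Q)\in\cC$ is defined for $Q\in\cP$. We first show that the classes $[M_C\ot W(Q)]$ form a $\Z$-basis. By Proposition \ref{prop:plus} and (F1), it suffices to treat specializable modules and $Q\in\cP^0$.

Let $P=P_C+Q\in\cP_\bn$. The composition factors of $M_C\ot W(Q)$ are among those of $W(P)$. Those having a weight of norm $|\la^C(\bn)|$ are of the form $M(P,C')$ with $P_{C'}\subset P$, and they occur at most once. Such a module occurs if and only if $M_C\simeq M(P_C,C')$. This holds for $C'=C$, and it implies $\Sep(C)\subset\Sep(C')$ by Theorem \ref{thm:iso} and Lemma \ref{lem:walls}(ii). The norms form a discrete set. Ordering first by the norm and then by $-|\Sep(C)|$, we see that the transition matrix to the basis of Theorem \ref{thm:main}(iii) is unitriangular.

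It remains to prove that $\mathcal I$ annihilates $K_0(\cC_\theta)$. As $K_0(\cC)$ is commutative, it suffices to show that $M\ot V$ and $M\ot\vartheta^*V$ have the same traces for $V\in\cC$, when $M$ is a $\cB$-subquotient of some $V'\in\cC$. We use the tensor K-matrix
\[
\mathbb K=(\id\ot\vartheta)(\mathcal R_{21})\,(1\ot\Upsilon)\,\mathcal R,
\]
where $\mathcal R$ is the universal R-matrix. It satisfies $\mathbb K\Delta(b)=(\id\ot\vartheta)\Delta(b)\,\mathbb K$ for $b\in\cB$. By \cite{AV24a}, its first leg is supported on $\cB$: up to a diagonal factor which depends on the first leg only through its $\mathsf Q^\theta$-weight, $\mathbb K$ is a series of elements of $\cB\ot U$. In each of its three factors, the second leg has non-negative degree. So $(\id\ot\Sigma_w)(\mathbb K)$ acts on $V'\ot V$ by a power series in $w$ with invertible constant term, and it induces such a series on $M\ot V$. We conclude as in Proposition \ref{prop:K}. The last claim follows, since $M_{C_0}$ is the trivial module.
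\end{proof}

\subsection{Arbitrary modules of type $\mathbf 1$}

\begin{theorem}\label{thm:type1}
Every irreducible $\cB$-module $M$ of type $\mathbf 1$ is isomorphic to $M^0\ot L(P^+)$, for a unique irreducible specializable module $M^0$ of type $\mathbf 1$ and a unique multiset $P^+$ in $\cY^+$. It lies in $\cC_\theta$ if and only if $M^0$ is integral. In particular, if $K_+$ and $K_-$ are simply connected, Theorem \ref{thm:main} classifies all irreducible $\cB$-modules of type $\mathbf 1$.
\end{theorem}

\begin{proof}
Given the factorization, the other claims follow from Proposition \ref{prop:plus} and Theorems \ref{thm:exhaust} and \ref{thm:main}. We prove its existence by induction on $\dim M$.

\emph{Step 1: the choice of $s$.} Consider the traces on $M$ of the words in the $B_i$, $i\notin X$, and in a finite set of generators of $H_\cO$. By \cite{Pr76}, they are polynomials over $\mathbb Q$ in finitely many of them, homogeneously for the number of letters $B_i$. Words without such letters have traces in $\cO$, since $M$ is of type $\mathbf 1$. So there is an $s\in\cO$ of minimal valuation such that all traces of $\cB^s$ lie in $\cO$. By Burnside's theorem and the non-degeneracy of the trace form, $M$ has a $\cB^s_\fo$-lattice $M_\fo$. If $s$ is a unit, we are done. Otherwise, some word involving an $sB_i$ has trace in $\cO^\times$, so that $M$ is not $s$-nilpotent.

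\emph{Step 2: the reduction.} By Lemma \ref{lem:ideals}, the action of $\fl$ on $\ol M$ is a sum of two commuting actions, through $\fl/z^{-n}\fu$ and through $\fL/f\fL$. We call them the \emph{singular} and \emph{regular} parts. On an irreducible subquotient, the singular part of $\fu$ acts by a character of $\fu/[\fl,\fu]$. This space is spanned by the $f_i$ with $i\in\Ins$. Such an $f_i$ is nilpotent on $\ol M$ by \eqref{eq:eigen}, and so is its regular part. Therefore, the singular part of $\fu$ acts nilpotently.

The regular part factors through $\fg[[u]]$, with $\fg=\bigoplus_{x\in Z}\fg_x$. This is the twisted current algebra of $\fg\oplus\fg$ for the flip, so that Proposition \ref{prop:corner} applies to it. Let $\la$ be a dominant $\fg$-weight of $\ol M$ of maximal norm, with coefficients $n_j$ indexed by the nodes of $\fg$. Form $S$ and $\WW$ as in Section \ref{ss:family}, with $\bar y_j=j$.

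\emph{Step 3: a universal module.} Set $\cB_m=\bigoplus_{|J|=m}H^+_\fo s^mB_J$. By Lemma \ref{lem:forms}(i), the $n$-th power of the ideal of $\cB^s_\fo$ generated by $s$ and the $sB_i$ is $\bigoplus_ms^{\max(n-m,0)}\cB_m$. So the completion $\wh\cB$ at this ideal is the product of the $\pi$-adic completions of the $\cB_m$. Its reduction is the $\fu$-adic completion $\wh U(\fl)$. Set
\[
T=\wh\cB[[v_{j,k}]]\qquad\text{and}\qquad N=T\ot_S\WW .
\]
Then $N$ is a free right $T$-module, on which $\cB^s_\fo$ acts from the left through $(\id\ot\Sigma_s)\Delta$. Let $\cJ$ be the kernel of the map $T\to U(\fl/\fu)$. It is topologically nilpotent. We apply Section \ref{ss:lift} to $R^\circ=\cB^s_\fo$ and the annihilator $\cK$ of $\ol M\oplus N/N\cJ$. Then $R$ acts continuously on $M_\fo$ and $N$.

The kernel of $\ol R_n\to\ol R_1$ is nilpotent, and $\fu$ has no non-zero nilpotent ideals. So $\fu$ does not inject into $\ol R_n$. By Lemma \ref{lem:ideals}, $\ol R_n$ is generated by commuting singular and regular parts. In the former, $\fu$ generates a nilpotent ideal, and the latter is finite-dimensional and $|\la|$-bounded. Indeed, both statements hold for $n=1$ and persist under nilpotent extensions.

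Lift the idempotent $1_\la$ of the regular part to $e\in R$. The projective $T$-module $eN$ is free of rank one, since this is true modulo $\pi$. Lifting the obvious generator, we get a homomorphism $\phi:A=eRe\to T$. Arguing as for Theorem \ref{thm:exhaust}, Proposition \ref{prop:corner} and \eqref{eq:eval} show that $\bar\phi$ identifies $\ol A$ with the closed subalgebra $\wh U(\fl)[[p_{j,m}]]$ of symmetric series in $\wh U(\fl)[[v_{j,k}]]$. Choose monomials $m_1=1,\dots,m_l$ in the $v_{j,k}$ forming a basis over the symmetric series. By Lemma \ref{lem:lift},
\[
T=m_1\phi(A)\oplus\dots\oplus m_l\phi(A)\simeq A^l .
\]

\emph{Step 4: conclusion.} The $T$-module $Y=T\ot_AeM_\fo$ is thus free of finite rank over $\fo$, and it contains $eM_\fo$ as an $A$-submodule. Since $e(N\ot_TY)\simeq Y$, the module $M$ is a composition factor of $N\ot_TY\ot_\fo\F$. The ideal $\cJ$ lies in the Jacobson radical of $T$, so it acts nilpotently on $\ol Y$. Hence, every irreducible subquotient $Y'$ of $Y\ot_\fo\F$ is $s$-nilpotent, and the $v_{j,k}$ act on it by scalars in $\fm$. It follows that $M$ is a composition factor of $Y'\ot W(P)(s)$, for some such $Y'$ and some $P\subset\cY^0$.

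By Lemma \ref{lem:decouple} and (F1), $M\simeq M'\ot L(P')(s)$, where $M'$ is irreducible and $s$-nilpotent and $P'\subset\cY^0$. By Step 1, $P'$ is non-empty, so that $\dim M'<\dim M$. Moreover, $M'$ is of type $\mathbf 1$, being a quotient of the tensor product of $M$ with a dual of $L(P')(s)$. By induction, $M\simeq M^0\ot L(P_1)\ot L(P'\cdot s)$ with $P_1\subset\cY^+$. The product of the last two factors is irreducible, and equals $L(P_1+P'\cdot s)$.
\end{proof}

\section{Examples}\label{s:ex}

In this section, we make the parameter set explicit in some cases, beginning with the three Satake diagrams of affine $\fsl_2$.

\subsection{The $q$-Onsager algebra}
Let $(X,\tau)=(\emptyset,\id)$. Both $K_\pm$ are one-dimensional tori, so that $|\Ch_\pm|=2$ and $K_0(\cC_\theta)$ has rank $4$. For $\gamma_i=-1$ and $\sigma_i=0$, the generators act on the fundamental modules by
\[
B_0=\begin{pmatrix}0&a^{-1}\\a&0\end{pmatrix},\qquad
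B_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad(a\in\F^\times).
\]
Thus $\iota(a)=a^{-1}$, and the two walls carry the points $a=\pm1$. A multiset $P$ gives $1$, $2$ or $4$ irreducible modules, according as it contains none, one or both of them. The character $B_i\mapsto[m_i]_q$ is of type $\mathbf 1$ for all $m_0,m_1\in\Z$. Its weights at $x_\pm$ are $(m_1\pm m_0)/2$, so that it lies in $\cC_\theta$ if and only if $m_0+m_1$ is even.

\subsection{The augmented and invariant $q$-Onsager algebras}
For $(X,\tau)=(\emptyset,(0\,1))$, one of $K_\pm$ is a torus and the other is $SL_2$. There is one wall, and the rank is $2$. For $(X,\tau)=(\{1\},\id)$, we have $K_\pm=SL_2$, and the irreducible modules of type $\mathbf 1$ are parametrized by $\cP$.

\subsection{Higher rank}
If $\wh\fg$ is untwisted and $X=I\setminus\{0\}$, then $\theta_\pm=\id$, and again $\cP$ parametrizes all irreducible modules of type $\mathbf 1$. The same holds in type $\mathsf A^{(1)}_{2n-1}$ with $X=\{1,3,\dots,2n-1\}$ and $\tau=\id$, where $K_\pm=Sp_{2n}$. In this case, $\iota$ exchanges the nodes $i$ and $2n-i$. An element of $\cP$ amounts to $n-1$ arbitrary polynomials and one self-reciprocal polynomial of even degree, as in \cite[Thm.~4.8]{GM10}. For the split pair of type $\mathsf E_8^{(1)}$, we have $|\Ch_\pm|=|W(\mathsf E_8)|/|W(\mathsf D_8)|=135$, and $K_0(\cC_\theta)$ has rank $135^2$.

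\begin{thebibliography}{ALPV26}

\bibitem[ALPV26]{ALPV26} A. Appel, J.-R. Li, T. Prze\'zdziecki, B. Vlaar, {\it Quantum loop symmetric pairs and meromorphic abelian K-matrices}. arXiv:2611.17138.

\bibitem[AV22]{AV22} A. Appel, B. Vlaar, {\it Universal K-matrices for quantum Kac-Moody algebras}. Represent. Theory {\bf 26} (2022): 764--824.

\bibitem[AV24a]{AV24a} A. Appel, B. Vlaar, {\it Tensor K-matrices for quantum symmetric pairs}. arXiv:2402.16676.

\bibitem[AV24b]{AV24} A. Appel, B. Vlaar, {\it Boundary transfer matrices arising from quantum symmetric pairs}. arXiv:2410.21654.

\bibitem[AV25]{AV25} A. Appel, B. Vlaar, {\it Trigonometric K-matrices for finite-dimensional representations of quantum affine algebras}. J. Eur. Math. Soc. (2025), arXiv:2203.16503.

\bibitem[CFS08]{CFS08} V. Chari, G. Fourier, P. Senesi, {\it Weyl modules for the twisted loop algebras}. J. Algebra {\bf 319} (2008): 5016--5038.

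\bibitem[CKO17]{CKO17} V. Chari, D. Kus, M. Odell, {\it Borel--de Siebenthal pairs, global Weyl modules and Stanley--Reisner rings}. arXiv:1706.08765.

\bibitem[CP95]{CP95} V. Chari, A. Pressley, {\it Quantum affine algebras and their representations}. CMS Conf. Proc. {\bf 16} (1995): 59--78.

\bibitem[CP98]{CP98} V. Chari, A. Pressley, {\it Twisted quantum affine algebras}. Comm. Math. Phys. {\bf 196} (1998): 461--476.

\bibitem[CP01]{CP01} V. Chari, A. Pressley, {\it Weyl modules for classical and quantum affine algebras}. Represent. Theory {\bf 5} (2001): 191--223.

\bibitem[FM01]{FM01} E. Frenkel, E. Mukhin, {\it Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}. Comm. Math. Phys. {\bf 216} (2001): 23--57.

\bibitem[FMS13]{FMS13} G. Fourier, N. Manning, A. Savage, {\it Global Weyl modules for equivariant map algebras}. arXiv:1303.4437.

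\bibitem[FR99]{FR99} E. Frenkel, N. Reshetikhin, {\it The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras}. Contemp. Math. {\bf 248} (1999): 163--205.

\bibitem[Ga78]{Ga78} H. Garland, {\it The arithmetic theory of loop algebras}. J. Algebra {\bf 53} (1978): 480--551.

\bibitem[GM10]{GM10} L. Gow, A. Molev, {\it Representations of twisted $q$-Yangians}. Selecta Math. {\bf 16} (2010): 439--499.

\bibitem[GRW]{GRW} N. Guay, V. Regelskis, C. Wendlandt, {\it Representations of twisted Yangians of types B, C, D: I, II}. arXiv:1605.06733, arXiv:1708.00968.

\bibitem[He10]{He10} D. Hernandez, {\it Kirillov--Reshetikhin conjecture: the general case}. Int. Math. Res. Not. (2010): 149--193.

\bibitem[IK05]{IK05} N. Iorgov, A. Klimyk, {\it Classification theorem on irreducible representations of the $q$-deformed algebra $U'_q(\mathfrak{so}_n)$}. Int. J. Math. Math. Sci. (2005): 225--262.

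\bibitem[IT10]{IT10} T. Ito, P. Terwilliger, {\it The augmented tridiagonal algebra}. Kyushu J. Math. {\bf 64} (2010): 81--144.

\bibitem[Jo85]{Jo85} A. Joseph, {\it On the Demazure character formula}. Ann. Sci. \'Ec. Norm. Sup. {\bf 18} (1985): 389--419.

\bibitem[Ka02]{Ka02} M. Kashiwara, {\it On level-zero representations of quantized affine algebras}. Duke Math. J. {\bf 112} (2002): 117--175.

\bibitem[Ko14]{Ko14} S. Kolb, {\it Quantum symmetric Kac-Moody pairs}. Adv. Math. {\bf 267} (2014): 395--469.

\bibitem[KM26]{KM26} S. Kolb, S. Meereboer, {\it Integrability, branching and specialization for quantum symmetric pairs}. arXiv:2612.50754.

\bibitem[Koo93]{Koo93} T. Koornwinder, {\it Askey--Wilson polynomials as zonal spherical functions on the $SU(2)$ quantum group}. SIAM J. Math. Anal. {\bf 24} (1993): 795--813.

\bibitem[LP25]{LP25} J.-R. Li, T. Prze\'zdziecki, {\it Boundary $q$-characters of evaluation modules for split quantum affine symmetric pairs}. arXiv:2504.14042.

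\bibitem[Mo98]{Mo98} A. Molev, {\it Finite-dimensional irreducible representations of twisted Yangians}. J. Math. Phys. {\bf 39} (1998): 5559--5600.

\bibitem[NSS12]{NSS12} E. Neher, A. Savage, P. Senesi, {\it Irreducible finite-dimensional representations of equivariant map algebras}. Trans. Amer. Math. Soc. {\bf 364} (2012): 2619--2646.

\bibitem[Pr76]{Pr76} C. Procesi, {\it The invariant theory of $n\times n$ matrices}. Adv. Math. {\bf 19} (1976): 306--381.

\bibitem[Sc26]{Sc26} P. Schl\"osser, {\it Characters of quantum symmetric pairs}. arXiv:2608.25613.

\bibitem[St75]{St75} R. Steinberg, {\it On a theorem of Pittie}. Topology {\bf 14} (1975): 173--177.

\bibitem[Wa25]{Wa25} H. Watanabe, {\it Finite-dimensional irreducible representations of twisted loop algebras of the second kind}. arXiv:2506.02379.

\end{thebibliography}
\end{document}
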